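\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\osp}{\mathfrak{osp}}
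\newcommand{\so}{\mathfrak{so}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Foam}{\mathrm{Foam}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Odd $\gl(N)$ link homology]{Khovanov--Rozansky $\gl(N)$ homology has\\ an odd counterpart for every $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an odd $\gl(N)$ link homology for every $N$. It is the specialization at $\pi=-1$ of a covering invariant, which is a complex over a graded ring with degree zero part $\Z[\pi]/(\pi^2-1)$. A specialization with $\pi=1$ is the integral Khovanov--Rozansky complex. We then show that for $N=2$ the odd theory is the odd Khovanov complex with higher terms added to its differential. The covering invariant comes from a motivic spectrum in which $\pi$ is the quadratic form $\langle-1\rangle$. Its complex points give the even theory and its real points give the odd theory.
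\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Khovanov homology has a second integral form, the odd Khovanov homology of Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}. The two theories agree modulo $2$, and Putyra \cite{Pu} showed that they are the specializations at $\pi=\pm1$ of one complex over $\Z[\pi]/(\pi^2-1)$. The search for the same phenomenon in higher rank has been guided by quantum covering groups \cite{CHW}, where $\pi$ interpolates between a quantum group and a quantum supergroup. Clark \cite{Cl} built link invariants from the covering group of $\osp(1|2n)$, and proved that their two specializations differ by a change of variable and a scalar. This is the decategorified form of the odd $\so(2n+1)$ homology proposed by Mikhaylov and Witten \cite{MW}.

That approach does not reach the $\gl(N)$ homologies of Khovanov and Rozansky \cite{KR}, and here the evidence has been negative. Ellis and Lauda \cite{EL} observed that covering groups suggest there is no odd theory for $N>2$. Schelstraete and Vaz \cite{SV} record that none is known, and point out an obstruction: an odd dot $x$ satisfies $2x^2=0$, whereas the homology $\Z[x]/(x^N)$ of the unknot is torsion free. Khovanov, Putyra and Vaz \cite{KPV} met an obstacle to the third Reidemeister move for odd Soergel bimodules.

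\subsection{}
In this paper we show that an odd $\gl(N)$ homology exists once the ground ring is slightly enlarged. Put
\[
\Lambda=\Z[\eta,\rho]/\bigl(\eta(2+\eta\rho),\ \rho(2+\eta\rho)\bigr),\qquad \pi=1+\eta\rho,
\]
and give $\rho$ weight $1$ and $\eta$ weight $-1$. The weight zero part of $\Lambda$ is $\Z[\pi]/(\pi^2-1)$. In the quotient $\Lambda/(\eta,\rho)=\Z$ we have $\pi=1$. Setting $\pi=-1$ gives
\[
\Lambda_\odd=\Z[\eta,\rho]/(2+\eta\rho),
\]
and the two quotients meet in $\F_2$. Our result is the following (see Theorems \ref{thm:inv}, \ref{thm:even} and \ref{thm:odd} and Proposition \ref{prop:real}).

\begin{thm*}
For each $N\ge1$ and each oriented link $L$ there is a bounded complex $\cC_N(L)$ of finitely generated free graded $\Lambda$-modules, whose homotopy type is an invariant of $L$. Put $\cC_N^\odd(L)=\cC_N(L)\otimes_\Lambda\Lambda_\odd$.
\begin{enumerate}
\item Setting $\eta=\rho=0$ in $\cC_N(L)$ gives the integral $\gl(N)$ Khovanov--Rozansky complex, up to homotopy equivalence. In particular $\cC_N^\odd(L)$ lifts the Khovanov--Rozansky complex over $\F_2$ and categorifies the $\gl(N)$ polynomial.
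\item Setting $\rho=1$ in $\cC_N^\odd(L)$ gives the integral cochains of a finite spectrum $X_N(L)$, which is also an invariant of $L$. For the unknot it is $\R\PP^{N-1}_+$.
\item If $(C_\odd,d_\odd)$ is the odd Khovanov complex of a closed braid diagram of $L$, then
\[
\cC_2^\odd(L)\simeq\bigl(C_\odd\otimes\Lambda_\odd,\ d_\odd+\rho d_1+\rho^2d_2+\cdots\bigr),
\]
where $d_m$ raises the homological degree by $m+1$. In particular there is a spectral sequence from integral odd Khovanov homology to $H^*(X_2(L);\Z)$.
\end{enumerate}
\end{thm*}

The unknot shows how the obstruction is avoided. Its complex has basis $1,x,\dots,x^{N-1}$, with $dx^j=\eta x^{j+1}$ for odd $j$. This differential is invisible in the even theory and vanishes for $N=2$. For $N\geq3$ it makes $x^2$ a $2$-torsion class in the odd theory.

The complex $\cC_N(L)$ is extracted from a motivic spectrum $M_N(L)$ over $\R$. The ring $\Lambda$ is a quotient of the Milnor--Witt $K$-theory of $\R$, and $\pi$ is the quadratic form $\langle-1\rangle$, which has rank $1$ and signature $-1$. The spectrum is a motivic exponential sum over a variety of flags lying above a Quot scheme. It needs no supergroup, and it is defined in the same way for all $N$.

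Several ingredients have precedents. Eberhardt, Naisse and Wilbert \cite{ENW} related odd arc algebras to real two-row Springer fibers, and this suggests looking at real points. Markov traces were realized on flag varieties by Webster and Williamson \cite{WW} and by Trinh \cite{Tr}. Oblomkov and Rozansky \cite{OR} close braids using a potential and a stability condition, in a coherent setting. Kitchloo \cite{Ki} constructed a filtered spectrum from complex Bott--Samelson spaces, from which $\gl(N)$ homology is recovered by twisting the cohomology theory \cite{MG}. For $N=2$, spectra refining both the even and odd theories were built combinatorially in \cite{SSS}.

We do not prove that the terms $d_m$ in (3) can be removed. Thus for $N=2$ we obtain a deformation of the odd Khovanov complex, which may differ from that complex. We also do not treat cobordisms or the family $\osp(1|2n)$.

\subsection{}
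Section 2 fixes our conventions for sheaves and proves a Fourier inversion formula on the Quot scheme. In Section 3 we define a trace on the Hecke category, check the Markov moves, and construct $\cC_N(L)$. Section 4 identifies the even specialization. Section 5 treats the odd specialization for $N=2$ by Morse theory.

\section{Sheaves, exponential sums and kernels}

\subsection{Sheaves}
Varieties are defined over $k=\R$. A \emph{sheaf} on $Y$ is an object of the stable motivic homotopy category $\SH(Y)$, and we use the six operations \cite{Ay1,CD}. We also use stacks $[Y/\GL_n]$ with $Y$ quasi-projective. The formalism extends to these by descent, with $f_!$ defined for representable $f$ \cite{KhR}. For a variety $p:Y\to\operatorname{Spec}k$ we write $\int_Y\cG=p_!\cG$. Pullbacks are usually omitted from the notation.

A virtual vector bundle $\xi$ gives an invertible Thom twist $\Sigma^\xi$, which is additive in exact sequences, with $\Sigma^1=(1)[2]$. For a line bundle $\cL$ we have $\Sigma^{\cL}\cong\Sigma^{\cL^\vee}$, because $\cL\setminus0\cong\cL^\vee\setminus0$. We use the following standard facts.
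\begin{enumerate}
\item[(a)] If $p$ is a torsor under a vector bundle $U$, then $p_*\one\cong\one$ and $p_!\one\cong\Sigma^{-U}\one$.
\item[(b)] Let $i:D\to Y$ be a smooth divisor in a smooth $Y$, with normal bundle $\nu$ and complement $j$. There are exact triangles
\[
j_!\one\to\one\to i_*\one,\qquad i_*\Sigma^{-\nu}\one\to\one\to j_*\one,
\]
containing the restriction map and the Gysin map. They are compatible with transverse pullback, and $\underline{\Hom}(j_*\one,\one)\cong j_!\one$.
\item[(c)] Twists commute with $j_!$ and $j_*$. So $\Sigma^\xi j_!\one$ and $\Sigma^\xi j_*\one$ depend only on $\xi|_{Y\setminus D}$.
\end{enumerate}

By \cite{DG}, $\SH$ is the initial cocomplete coefficient system. It therefore maps to motives (that is, modules over the motivic cohomology spectrum $H\Z$), and to the derived categories of sheaves of abelian groups on $Y(\C)$ and on $Y(\R)$. These functors commute with $f^*$, $\otimes$, $f_!$, Thom twists and the triangles in (b) \cite{Ay2}. Our arguments up to Theorem \ref{thm:inv} apply verbatim in each of these settings.

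\subsection{Exponential sums}
Let $u:\Aff^1\setminus\{1\}\to\Aff^1$ be the inclusion. Following Laumon \cite{La}, we use $\psi=u_*\one$ in place of an additive character, and write $\psi(f)=f^*\psi$ for a function $f$. We have $\psi(0)=\one$, and $\int_{\Aff^1}\psi=0$ by (a) and (b).

\begin{lem}\label{lem:orth}
Let $p:Y\to S$ be a torsor under a vector bundle $U$, and let $f$ be a function on $Y$ which is affine on the fibers, with linear part $\lambda\in U^\vee$. Let $i:S_0\to S$ be the zero locus of $\lambda$, over which $f$ descends to a function $f_0$. Then $p_!\psi(f)\cong i_*\Sigma^{-U}\psi(f_0)$.
\end{lem}
\begin{proof}
Over $S_0$ this is (a). Over the complement, $(p,f):Y\to S\times\Aff^1$ is a torsor under $\ker\lambda$. There $p_!\psi(f)$ is a twist of $\int_{\Aff^1}\psi=0$.
\end{proof}

Fix $N\geq1$. A pair $(x,\varphi)\in\End V\times\Hom(V,k^N)$ is \emph{observable} if $\ker\varphi$ contains no nonzero $x$-stable subspace. Observable triples $(V,x,\varphi)$ with $\dim V=n$ have no automorphisms. By duality, their moduli space $Q_n$ is the Quot scheme of length $n$ quotients of $k[z]^N$. The characteristic polynomial of $x$ is a proper map $Q_n\to\Aff^n$.

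\begin{lem}\label{lem:nilp}
Let $V$ be a vector bundle on $S$ with an endomorphism $y$ which is not nilpotent at any point. Let $p$ be the projection to $S$ from the space of observable pairs on $V$. Then $p_!\psi(\tr xy)=0$.
\end{lem}
\begin{proof}
We use induction on the rank of $V$. Since $y$ is nowhere zero, the integral over all pairs $(x,\varphi)$ vanishes by Lemma \ref{lem:orth}. Stratify these pairs by the dimension of $W=\bigcap_m\ker\varphi x^m$. The open stratum $W=0$ consists of the observable pairs, so it suffices to show that every other stratum contributes zero.

A point of such a stratum is a subspace $W\neq0$, an observable pair $(\bar x,\bar\varphi)$ on $V/W$, and a lift $x$ of $\bar x$. The lifts form a torsor under $\Hom(V,W)$, and the linear part of $\tr xy$ along this torsor vanishes exactly when $yW=0$. In that case $y$ induces a non-nilpotent endomorphism $\bar y$ of $V/W$, and $\tr xy=\tr\bar x\bar y$. Now apply Lemma \ref{lem:orth} and the inductive hypothesis.
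\end{proof}

\begin{prop}\label{prop:fourier}
Let $\cS=[Y/\GL_n]$, with tautological bundle $V$, and let $\cG$ be a sheaf on $\cS$. Let $\fa\subset\End V$ be a subbundle, with annihilator $\fa^\perp$ under the trace form. Then
\[
\int_{x\in\fa^\perp}\cG\otimes\psi(\tr x)\ \cong\int_{g\in\fa\cap\GL(V)}\Sigma^{\fa}\cG\otimes\psi\bigl(\tr x(1-g)\bigr),
\]
where both integrals also run over $\cS$ and over observable $(x,\varphi)$. In particular the left side vanishes if no fiber of $\fa$ contains an invertible map.
\end{prop}
\begin{proof}
Consider the right side with $g$ ranging over all of $\fa$. Integrating first over $g$ gives the left side, by Lemma \ref{lem:orth}. Where $g$ is not invertible, $1-g$ is not nilpotent. So that locus contributes zero, by Lemma \ref{lem:nilp}.
\end{proof}

\subsection{Kernels}
A \emph{kernel} on $n$ strands is a sheaf on the stack of triples $(V,F,F')$, where $F,F'$ are complete flags in an $n$-dimensional space $V$. We put $\cL_i=F_i/F_{i-1}$ and $\cL'_i=F'_i/F'_{i-1}$. Kernels are composed by convolution,
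\[
(K*K')(F,F'')=\int_{F'}K(F,F')\otimes K'(F',F''),
\]
and the unit $\delta$ is the sheaf $\one$ on the diagonal.

For $1\leq i<n$, consider the closed substack on which $F_m=F'_m$ for all $m\ne i$. The diagonal is a divisor in it. Let $j$ be the complement of the diagonal, and put $\nu=\Hom(\cL'_i,\cL'_{i+1})$. On this substack we define
\[
B_i=\one,\qquad T_i=j_!\one,\qquad T_i^{-1}=\Sigma^\nu j_*\one .
\]
By (b) there are exact triangles
\begin{equation}\label{eq:triangles}
T_i\to B_i\to\delta,\qquad \delta\to\Sigma^\nu B_i\to T_i^{-1}.
\end{equation}
Off the diagonal we have $\cL_i\cong\cL'_{i+1}$ and $\cL_{i+1}\cong\cL'_i$. So we may equally well define $T_i^{-1}$ using $\Hom(\cL_i,\cL_{i+1})$ in place of $\nu$.

\begin{lem}\label{lem:braid}
The kernels $T_i$ satisfy the braid relations, and $T_i^{-1}$ is inverse to $T_i$.
\end{lem}
\begin{proof}
The two sides of a braid relation are both the extension by zero of $\one$ from the same relative position. In $(T_i*T_i^{-1})(F,F'')$ the flag $F'\neq F$ runs over an affine line, and the twist is by its tangent bundle. If $F=F''$ the integral is $\one$, by (a). If $F\ne F''$ we are integrating the cone of the Gysin map of a point in an affine line, and we get zero. The other product is symmetric.
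\end{proof}

\section{The trace and link invariants}

\subsection{The trace}
Let $Z_n$ be the variety of tuples $(V,x,\varphi,F,F')$ such that $\dim V=n$, the pair $(x,\varphi)$ is observable, and $xF'_i\subset F_{i-1}$ for all $i$.

\begin{dfn}
The \emph{trace} of a kernel $K$ is $\Tr(K)=\int_{Z_n}K\otimes\psi(\tr x)\in\SH(k)$.
\end{dfn}

Let $\fb(F)\subset\End V$ be the stabilizer of $F$. Its class is $\sum_{i\le m}\cL_m^\vee\cL_i$.

\begin{lem}\label{lem:cyclic}
\begin{enumerate}
\item If $\xi$ is a Laurent polynomial in the $\cL_i$ and $\cL_i'$, then $\Tr(\Sigma^\xi K)$ is unchanged when $\cL_i'$ is replaced by $\cL_i$ in $\xi$.
\item $\Tr(K*K')\cong\Tr\bigl(K'*\Sigma^{\fb(F)-\fb(F')}K\bigr)$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Proposition \ref{prop:fourier} to $\fa=\{g\mid gF_i\subset F'_i\text{ for all }i\}$, whose annihilator is the space of $x$ defining $Z_n$. This gives
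\[
\Tr(K)\cong\int_{(V,x,\varphi,F,g)}\Sigma^{\fb(F)}K(F,gF)\otimes\psi\bigl(\tr x(1-g)\bigr),
\]
with $g\in\GL(V)$. Here $g$ identifies $\cL_i$ with $\cL_i'$, which proves (1). For $K*K'$ the integrand contains $\Sigma^{\fb(F)}K(F,F^1)\otimes K'(F^1,gF)$. Put $F^2=gF$. Then $g$ identifies $K(F,F^1)$ with $K(F^2,gF^1)$ and $\fb(F)$ with $\fb(F^2)$, which proves (2).
\end{proof}

Let $\beta=\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_\ell}^{\epsilon_\ell}$ be a braid word. We draw $\sigma_i$ as a negative crossing. The kernel $T_{i_1}^{\epsilon_1}*\cdots*T_{i_\ell}^{\epsilon_\ell}$ is an integral over chains of flags $F^0,\dots,F^\ell$. A \emph{decoration} is a Laurent polynomial $\xi$, with integer coefficients, in the lines $F^a_i/F^a_{i-1}$. We write $\Tr(\beta,\xi)$ for the trace with the twist $\Sigma^\xi$ inserted. Each of these lines belongs to a segment of the closed braid.

\begin{lem}\label{lem:decor}
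The object $\Tr(\beta,\xi)$ depends only on the conjugacy class of $\beta$ and on the Laurent polynomial obtained from $\xi$ by setting all lines on each component $c$ of the closure equal to one variable $\cL_c$.
\end{lem}
\begin{proof}
By (c), any occurrence of a line may be moved through a crossing. By Lemma \ref{lem:cyclic}(1) it may be moved around the closure. So we can put $\xi$ on $F^0$, and then Lemma \ref{lem:braid} gives the braid relations. For conjugation, apply Lemma \ref{lem:cyclic}(2) with $K=T_i^{\pm1}$. Off the diagonal we have $\fb(F)-\fb(F')=\cL_{i+1}^\vee\cL_i-\cL_i^\vee\cL_{i+1}$. This is a line bundle minus its dual, so it gives the trivial twist.
\end{proof}

\subsection{Closing a strand}
Let $K$ be a kernel on $r\geq1$ strands. We write $K\boxtimes1$ for the kernel on $r+1$ strands which is supported on $F_r=F_r'=H$ and is pulled back from $(H,F,F')$.

At a point $(H,x,\varphi,F,F')$ of $Z_r$ the map $(x,\varphi):H\to H\oplus k^N$ is injective. Its cokernel is a vector bundle $E$ on $Z_r$ whose class is the trivial class $N$. Since $xH\subset F_{r-1}$, the first projection induces a surjection $E\to\cL_r$. Let $E'$ be its kernel, and let $\cL$ be the tautological line on $\PP(E)$.

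\begin{prop}\label{prop:markov}
There are isomorphisms
\begin{enumerate}
\item $\Tr(K\boxtimes1)\cong\int_{\PP(E)}K\otimes\psi(\tr x)$;
\item $\Tr((K\boxtimes1)*B_r)\cong\int_{\PP(E')}\Sigma^{-\cL^\vee\cL_r'}K\otimes\psi(\tr x)$;
\item $\Tr((K\boxtimes1)*T_r^{-1})\cong\Tr(\Sigma^{1-N\cL_r^\vee}K)[1]$;
\item $\Tr((K\boxtimes1)*T_r)\cong\Tr(K)[-1]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cS$ be the stack of tuples $(V,H,F,F')$, where $H\subset V$ is a hyperplane of dimension $r$ and $F,F'$ are flags in $H$. Put $A=F'_{r-1}$ and $\cL=V/H$. Let $P$ be the variety of observable pairs on $V$ over $\cS$ such that
\[
xV\subset H,\qquad xF_i'\subset F_{i-1}\quad(i<r).
\]
These conditions define a subbundle of $\End V$ containing $\Hom(V/A,H)$. Any $g$ in its annihilator satisfies $gH\subset A$, and so is not invertible. By Proposition \ref{prop:fourier},
\begin{equation}\label{eq:vanish}
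\int_P\cG\otimes\psi(\tr x)=0\quad\text{for every sheaf $\cG$ pulled back from $\cS$.}
\end{equation}

The map $x$ induces $\lambda:V/A\to\cL_r$. The variety $P$ is open in a vector bundle over $\cS$, on which $x\mapsto\lambda$ is a linear surjection. Hence $P$ is smooth, and
\[
P_0=\{\lambda(H/A)=0\},\qquad P_1=\{\lambda=0\}
\]
are smooth of codimensions $1$ and $2$. The normal bundle of $P_0$ is $\nu_0=\Hom(\cL'_r,\cL_r)$.

Restriction to $H$ is a map $P_0\to Z_r$ which preserves $\tr x$. Given an observable pair on $H$, an extension to $V$ with $xV\subset H$ is observable exactly when $(x,\varphi):V\to H\oplus k^N$ is injective. Therefore $P_0=\PP(E)$, with tautological line $\cL$, and $P_1=\PP(E')$. This proves (1). The complement $U=P_0\setminus P_1$ is a torsor over $Z_r$ under $\Hom(\cL_r,E')$, which has class $N\cL_r^\vee-1$. On $U$ the map $\lambda$ identifies $\cL$ with $\cL_r$. Let $\iota:U\to P$ be the inclusion.

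The remaining traces are integrals over the space $\widetilde P$ of points of $P$ together with a hyperplane $H'\supset A$ such that $\lambda(H'/A)=0$. The projection $b:\widetilde P\to P$ is the blow-up of $P_1$, and $\{H'=H\}$ is the strict transform of $P_0$. Let $j$ be the complement of this divisor. On that complement, $H'/A\cong\cL$ and $V/H'\cong\cL'_r$. We have to integrate $K\otimes\psi(\tr x)$ over $P$ against the sheaves
\[
b_*\one,\qquad \Sigma^{\cL^\vee\cL'_r}b_*j_*\one,\qquad b_*j_!\one
\]
in (2), (3) and (4) respectively.

The cone of $\one\to b_*\one$ is supported on $P_1$. There it is the compactly supported pushforward from the affine line bundle $\{H'\ne H\}$, which is $\Sigma^{-\cL^\vee\cL_r'}\one$. With \eqref{eq:vanish} this gives (2).

Next, the unit $\one\to b_*j_*\one$ is an isomorphism over $P_1$, by proper base change, (b) and (a). Away from $P_1$ the map $b$ is an isomorphism and $j$ is the complement of $U$. So there is a triangle
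\begin{equation}\label{eq:blowup}
\iota_!\Sigma^{-\nu_0}\one\to\one\to b_*j_*\one .
\end{equation}
On $U$ we have $\cL^\vee\cL_r'\cong\nu_0^\vee$, so the two twists cancel. By \eqref{eq:vanish} the trace in (3) is $\int_UK\otimes\psi(\tr x)[1]$, and (a) gives (3).

Finally apply $\underline{\Hom}(-,\one)$ to \eqref{eq:blowup}. We have $b^!\one=\Sigma^\tau\one$, where
\[
\tau=\Hom(H'/A,V/H')-\Hom(H'/A,\cL_r)
\]
is the virtual tangent bundle of $b$. Off the strict transform, $\tau=\cL^\vee(\cL_r'-\cL_r)$, and this expression is pulled back from $\cS$. We obtain a triangle
\[
b_*j_!\one\to\Sigma^{-\cL^\vee(\cL_r'-\cL_r)}\one\to\iota_*\Sigma^{1-\cL_r^\vee\cL'_r}\one .
\]
The middle term contributes zero by \eqref{eq:vanish}. The map $P_0\to Z_r$ is proper and pushes $\iota_*\one$ forward to $\one$, by (a). So the trace in (4) is $\Tr(\Sigma^{1-\cL_r^\vee\cL_r'}K)[-1]$, and Lemma \ref{lem:cyclic}(1) removes the twist.
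\end{proof}

\subsection{Normalization}
Let $L$ be the closure of $\beta$, and put $w=\sum_a\epsilon_a$. For a component $c$, let $n_c$ be its number of strands, and let $w_c$ be the sum of the $\epsilon_a$ over the crossings of $c$ with itself. The integers $n_c-w_c-1$ and $w-\sum_cw_c$ are even. Define
\[
\xi_\beta=\sum_c\frac{n_c-w_c-1}{2}\,(N\cL_c^\vee-1)-\frac{w-\sum_cw_c}{2}\,(N-1),\qquad
M_N(\beta)=\Tr(\beta,\xi_\beta)[w].
\]
We call an object of $\SH(k)$ \emph{cellular} if it lies in the triangulated subcategory generated by the spheres $\Sigma^j\one$, $j\in\Z$.

\begin{thm}\label{thm:inv}
The isomorphism class of $M_N(\beta)$ depends only on the oriented link $L$; we denote it by $M_N(L)$. Every $\Tr(\beta,\xi)$ is cellular, and in particular so is $M_N(L)$.
\end{thm}
\begin{proof}
Lemma \ref{lem:decor} gives invariance under conjugation, and allows us to move all decorations off the last strand of $\beta\sigma_n^{\pm1}$. Passing from $\beta$ to $\beta\sigma_n$ raises $w$ by one and does not change $\xi_\beta$. Passing to $\beta\sigma_n^{-1}$ lowers $w$ by one and adds $N\cL_c^\vee-1$ to $\xi_\beta$. These changes cancel those in Proposition \ref{prop:markov}(4) and (3). The first claim now follows from Markov's theorem.

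For the second, use induction on the length of $\beta$. By \eqref{eq:triangles}, modulo traces of shorter decorated words, we may change any crossing at the cost of changing the decoration. So we may assume that $L$ is an unlink. Markov moves then reduce us to the trivial braid with some decoration. The diagonal part of $Z_1$ is $\PP^{N-1}$, and by Proposition \ref{prop:markov} the diagonal part of $Z_n$ is an iterated $\PP^{N-1}$-bundle, on which $\tr x=0$. It is paved by affine spaces, so the integral of any $\Sigma^\xi\one$ over it is cellular.
\end{proof}

\subsection{The covering complex}
The Milnor--Witt ring $K^{MW}_*(\R)$ is generated by symbols $[a]$, $a\in\R^\times$, of weight $1$ and a central element $\eta$ of weight $-1$, subject to
\[
[a][1-a]=0,\qquad [ab]=[a]+[b]+\eta[a][b],\qquad \eta(2+\eta[-1])=0 .
\]
Sending $[a]$ to $\rho$ for $a<0$, and to $0$ for $a>0$, defines a homomorphism $K^{MW}_*(\R)\to\Lambda$. It takes $\langle-1\rangle=1+\eta[-1]$ to $\pi$.

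Let $\mathbf K$ be the zeroth homotopy module of the sphere, which is a commutative ring in $\SH(k)$. By Morel's theorem \cite{Mo}, $\Hom(\one,\mathbf K\wedge\Gm^{\wedge j}[s])$ is $K_j^{MW}(\R)$ for $s=0$, and it vanishes for $s\neq0$. Hence the $\mathbf K$-modules $\mathbf K\wedge\Gm^{\wedge j}$ generate the homotopy category of bounded complexes of finitely generated free graded $K_*^{MW}(\R)$-modules.

\begin{dfn}
For cellular $M$, let $\cC(M)$ be the complex corresponding to $M\wedge\mathbf K$, with scalars extended to $\Lambda$. The \emph{covering $\gl(N)$ complex} of $L$ is $\cC_N(L)=\cC(M_N(L))$.
\end{dfn}

The sphere $\Sigma^{-j}\one$ gives one generator, of weight $j$ and cohomological degree $j$. To a generator of weight $j$ and cohomological degree $s$ we assign \emph{homological degree} $s-j$ and \emph{quantum degree} $2j-(N-1)|L|$, where $|L|$ is the number of components.

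Let $r_\R$ be the real realization functor from $\SH(k)$ to spectra. It takes cellular objects to finite spectra. Let $X_N(L)$ be the Spanier--Whitehead dual of $r_\R M_N(L)$.

\begin{prop}\label{prop:real}
For cellular $M$, setting $\rho=1$ and $\eta=-2$ in $\cC(M)$ gives $r_\R M\wedge H\Z$. In particular this specialization of $\cC_N(L)$ computes $H^*(X_N(L);\Z)$.
\end{prop}
\begin{proof}
By Bachmann's theorem \cite{Ba}, $r_\R$ is the composite of inverting $\rho=[-1]$ and an equivalence of $\SH(k)[\rho^{-1}]$ with spectra. The relations above give $[b^2]=(2+\eta\rho)[b]$ and $\rho(2+\eta\rho)=0$, so $K_*^{MW}(\R)[\rho^{-1}]=\Z[\rho^{\pm1}]$. Thus $r_\R\mathbf K=H\Z$, and applying $r_\R$ to $M\wedge\mathbf K$ amounts to setting $\rho=1$.
\end{proof}

\begin{example}
For the unknot, $M_N=\int_{\PP^{N-1}}\one$ and $X_N=\R\PP^{N-1}_+$. The cells give generators $x^j$, $0\le j<N$. For reasons of degree, $dx^j$ is an integer multiple of $\eta x^{j+1}$. Comparing with $\R\PP^{N-1}$, we find that the multiple is $\pm1$ for odd $j$ and $0$ for even $j$.
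\end{example}

The odd theories for different $N$ are related in steps of two.

\begin{prop}
For $N\geq3$ we have $\dim H^*(X_N(L);\Q)\geq\dim H^*(X_{N-2}(L);\Q)$.
\end{prop}
\begin{proof}
Let $SO(2)$ rotate the first two coordinates of $\R^N$. It acts on $Z_n(\R)$, and our integrand is equivariant. At a fixed point, $SO(2)$ acts on $V$ preserving a complete real flag, and hence trivially. So $\varphi$ takes values in $\R^{N-2}$, and the fixed locus is the space $Z_n(\R)$ for $N-2$. The twists $\xi_\beta$ for $N$ and $N-2$ have the same orientation sheaf. The inequality follows from Borel's localization theorem for compactly supported cohomology.
\end{proof}

\section{Relating the covering and Khovanov--Rozansky complexes}

\subsection{The cube}
For $v\subset\{1,\dots,\ell\}$, call the letters of $\beta$ in $v$ \emph{thick} and the others \emph{thin}. Let $B_v$ be the convolution of the $B_{i_a}$ with $a\in v$. Let $M_v$ be its trace, twisted by $\xi_\beta$ and by the bundle $\nu$ of each thick letter with $\epsilon_a=-1$. By \eqref{eq:triangles}, $M_N(\beta)$ is the total object of a cube which has $M_v$ in homological degree $-\sum_{a\in v}\epsilon_a$. Its edges are restriction and Gysin maps. Each $M_v$ is cellular, by \eqref{eq:triangles} and Theorem \ref{thm:inv}.

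Let $\cD_n$ be the diagrammatic Soergel category of $\GL_n$ over $\Z$ \cite{EK}. Its objects are words in the $B_i$, each $B_i$ is self-biadjoint, and $\End(1)=\Z[x_1,\dots,x_n]$. We use two graded monoidal functors out of $\cD_n$.
\begin{itemize}
\item There is a functor to kernels on complex points with integer coefficients \cite[Theorem 10.6]{RiW}. It sends the two dot generators to the restriction and Gysin maps, and $x_i$ to $\pm c_1(\cL_i)$. We put $G(B)=H^*(\Tr B)$, computed on complex points.
\item There is a functor to the category of $\gl(N)$ foams over $\Z$ \cite{MSV,QR,RoW}, sending the dot generators to the zip and unzip foams. We put $\cF(B)=\Hom_{\Foam}(1,B)$, the state space of the closure of the web $B$.
\end{itemize}
The integral Khovanov--Rozansky complex of $\beta$ is the total complex of the cube $\cF(B_v)$, with the usual shifts.

Up to grading shifts, we have in $\cD_n$
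\begin{equation}\label{eq:hecke}
\begin{gathered}
B_iB_i\cong B_i\oplus B_i,\qquad B_iB_m\cong B_mB_i\quad(|i-m|>1),\\
B_iB_mB_i\oplus B_m\cong B_mB_iB_m\oplus B_i\quad(|i-m|=1).
\end{gathered}
\end{equation}
The same relations hold for kernels in motives, with shifts $(j)[2j]$, by the projective bundle and blow-up formulas. The next lemma is the familiar reduction of closed webs; compare \cite{Wu}.

\begin{lem}\label{lem:wu}
Every word $B$ on $n$ strands satisfies $B\oplus B'\cong B''$, where $B'$ and $B''$ are sums of shifts of words containing $B_{n-1}$ at most once.
\end{lem}
\begin{proof}
Consider two consecutive occurrences of $B_{n-1}$. By induction on $n$ we may assume that $B_{n-2}$ occurs at most once between them. Commuting letters then produces $B_{n-1}B_{n-1}$ or $B_{n-1}B_{n-2}B_{n-1}$, and \eqref{eq:hecke} lowers the number of occurrences of $B_{n-1}$.
\end{proof}

After a cyclic rotation, a word containing $B_{n-1}$ at most once is $A\boxtimes1$ or $(A\boxtimes1)B_{n-1}$, where $A$ is a word on $n-1$ strands.

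\begin{lem}\label{lem:pure}
The motive $\Tr(B)\wedge H\Z$ of a word $B$ is a finite sum of motives $\Z(-j)[-2j]$. The groups $G(B)$ and $\cF(B)$ are free of the same rank.
\end{lem}
\begin{proof}
In motives a Thom twist depends only on the rank, so $\Tr$ is invariant under rotation by Lemma \ref{lem:cyclic}(2). By Proposition \ref{prop:markov}(1),(2) and the projective bundle formula, the traces of $A\boxtimes1$ and $(A\boxtimes1)B_{n-1}$ are sums of $N$ and $N-1$ shifted copies of $\Tr(A)$. Maps between sums of the motives $\Z(-j)[-2j]$ are graded integer matrices, so such sums are closed under taking summands. The first claim follows from Lemma \ref{lem:wu} by induction on $n$. The state spaces $\cF$ obey the same rules, by the circle and digon decompositions of \cite{RoW}. So the ranks agree by the same induction.
\end{proof}

\subsection{Comparison with foams}

\begin{prop}\label{prop:foam}
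The graded functors $G$ and $\cF$ on $\cD_n$ are isomorphic.
\end{prop}
\begin{proof}
We have $\cF(1)=\Z[x_1,\dots,x_n]/(x_1^N,\dots,x_n^N)$. The same is true of $G(1)$, since it is the cohomology of an iterated projective bundle and each bundle $E$ has trivial class. Let $\lambda$ be the coefficient of $\prod_ix_i^{N-1}$, and consider the pairing
\[
\Hom_{\cD_n}(B,1)\times\Hom_{\cD_n}(1,B)\to\Z,\qquad (g,f)\mapsto\lambda(g\circ f).
\]

We claim that $\Hom_{\cD_n}(1,B)\to\cF(B)$ is onto. This property passes to sums and summands, and it is invariant under rotation because the $B_i$ are self-biadjoint. The circle and digon decompositions show that $\cF(A\boxtimes1)$ is spanned by $\cF(A)\boxtimes1$ multiplied by powers of $x_n$, and that $\cF((A\boxtimes1)B_{n-1})$ is spanned by these foams followed by a zip. So the claim follows from Lemma \ref{lem:wu}. By adjunction, $\Hom_{\cD_n}(B,1)\to\Hom_\Foam(B,1)$ is onto as well. The gluing pairing on foams is perfect, because the same decompositions reduce the closure of $B$ to empty webs. Hence $\cF(B)$ is the quotient of $\Hom_{\cD_n}(1,B)$ by the radical of our pairing, and this remains true modulo any prime.

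Now define $\alpha:\Hom_{\cD_n}(1,B)\to G(B)$ by $\alpha(f)=G(f)(1)$. If $\alpha(f)=0$, then every $g\circ f$ acts by zero on $G(1)$, so $f$ is in the radical. Thus the image of $\alpha$ surjects onto $\cF(B)$, both over $\Z$ and modulo any prime. By Lemma \ref{lem:pure}, $\alpha$ is onto modulo every prime, and hence onto. The resulting natural surjection $G(B)\to\cF(B)$ is a map of free groups of equal rank, so it is an isomorphism.
\end{proof}

\begin{thm}\label{thm:even}
The complex $\cC_N(L)/(\eta,\rho)$ is homotopy equivalent to the integral $\gl(N)$ Khovanov--Rozansky complex of $L$, compatibly with the homological and quantum gradings.
\end{thm}
\begin{proof}
The map $K_*^{MW}(\R)\to\Lambda/(\eta,\rho)$ factors through Milnor $K$-theory $K_*^M(\R)$, whose homotopy module is an $H\Z$-algebra. By Lemma \ref{lem:pure}, the complex of $M_v$ over $K_*^M(\R)$ is homotopy equivalent to a free module with zero differential. A generator of weight $j$ lies in cohomological degree $j$. So the complex of $M_N(\beta)$ is the sum of these modules with a differential which raises the homological degree of the cube. The component which raises it by $m+1$ has coefficients of weight $m$.

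In $\Lambda/(\eta,\rho)$ only $m=0$ survives. This component consists of the integer matrices of the edge maps in motives, which can be read off on complex points. So we obtain the cube $G(B_v)$, and Proposition \ref{prop:foam} applies. Finally, $\xi_\beta$ has rank $(N-1)(n-w-|L|)/2$. Hence the generator $1$ at the vertex $v=\emptyset$ has homological degree $0$ and quantum degree $(N-1)(w-n)$, as in \cite{KR}.
\end{proof}

\section{Relating the odd $\gl(2)$ and odd Khovanov complexes}

From now on $N=2$. Until Theorem \ref{thm:odd} we take real points and sheaves of abelian groups, so that a Thom twist is a shifted orientation sheaf. We may ignore $\xi_\beta$, since $2\cL_c^\vee$ is oriented.

Let $Z$ be the manifold of tuples $(V,x,\varphi,F^0,\dots,F^\ell)$ such that $(x,\varphi)$ is observable, $F^{a-1}$ and $F^a$ agree except possibly in position $i_a$, and $xF_i^\ell\subset F^0_{i-1}$ for all $i$. Put
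\[
f=\tr x,\qquad D_a=\{F^{a-1}=F^a\},\qquad Z_v=\bigcap_{a\notin v}D_a .
\]
The cube of the $M_v$ is obtained by integrating a cube of twisted constant sheaves on the $Z_v$ against $\psi(f)$.

\subsection{Critical points}
The group $\R_{>0}$ acts on $Z$ by scaling $x$. Our sheaves are \emph{conic}, that is, locally constant on its orbits. Let $\Phi\cG=(R\Gamma_{\{f\ge0\}}\cG)|_{f=0}$.

\begin{lem}\label{lem:local}
For conic $\cG$ there are natural isomorphisms
\[
\int_Z\cG\otimes\psi(f)\cong R\Gamma_c(\{f\le0\},\cG)\cong R\Gamma_c(\{f=0\},\Phi\cG).
\]
\end{lem}
\begin{proof}
On $\R$ we have $\psi=\Z_{(-\infty,1]}\oplus\Z_{[1,\infty)}$. The sheaf $f_!\cG$ is constant on $(0,\infty)$, so it has no compactly supported cohomology on $(0,1]$ or on $[1,\infty)$. This gives the first isomorphism.

Let $j$ be the inclusion of $\{f<0\}$. For the second isomorphism we need $R\Gamma_c(Z,j_*j^*\cG)=0$. The characteristic polynomial is a proper equivariant map $Z\to\R^n$, with positive weights on $\R^n$, and $-f$ is one of its coordinates. The pushforward of $j_*j^*\cG$ is therefore the $*$-extension of a conic sheaf on an open half-space, and its costalk at the origin vanishes. For a conic sheaf this costalk equals $R\Gamma_c$ \cite[Proposition 3.7.5]{KS}.
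\end{proof}

Replace each thick letter of the closed braid by a pair of turnbacks, and each thin letter by two parallel strands. We obtain a collection $S_v$ of circles in the plane, and these collections are the vertices of the usual cube of resolutions. The angles in the next lemma are those of Cautis and Kamnitzer \cite{CK}.

\begin{lem}\label{lem:tori}
The function $f$ is Morse--Bott on $Z_v$. Its critical locus $C_v$ is a torus with one angular coordinate $\theta_S$ for each circle $S\in S_v$. If $v$ and $v'$ differ by one letter, and circles $S,S'\in S_v$ merge in $S_{v'}$, then $C_{v'}\subset C_v$ is a level set of $\theta_S-\theta_{S'}$.
\end{lem}
\begin{proof}
Choose a basis in which $F^0$ is standard, and write $F^a=p_1\cdots p_aF^0$. Here $p_a$ lies in the minimal parabolic subgroup for $i_a$ if $a$ is thick, and $p_a=1$ otherwise. Then $x=y(p_1\cdots p_\ell)^{-1}$, with $y$ strictly upper triangular. The derivative of $f$ with respect to $y$ vanishes exactly when $F^\ell=F^0$. The derivative with respect to $p_a$, in the direction of an element $\zeta$ of the parabolic subalgebra at $F^a$, is
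\begin{equation}\label{eq:deriv}
-\tr(\zeta x).
\end{equation}
So the critical scheme is defined by $F^\ell=F^0$, by $xF^a_i\subset F^a_{i-1}$ for all $a$ and $i$, and by $xF^a_{i_a+1}\subset F^a_{i_a-1}$ for thick $a$.

On this scheme $x$ is nilpotent, and $u\mapsto\sum_{m\geq0}z^{-m-1}\varphi(x^mu)$ embeds $V$ in $k(\!(z)\!)^2/k[\![z]\!]^2$, with $x$ acting as $z$. Each flag becomes a chain of lattices. At a thick letter the condition reads $F_{i+1}=z^{-1}F_{i-1}$. So, up to powers of $z$, a critical point assigns a lattice to each region of the complement of $S_v$. The lattice $F_0$ is fixed, and the lattices on the two sides of a circle are adjacent. The regions form a tree, so the critical scheme is an iterated $\PP^1$-bundle. It is smooth, and so $f$ is Morse--Bott.

Give $\R(\!(z)\!)^2/\R[\![z]\!]^2=z^{-1}\R[z^{-1}]^2$ the inner product in which the monomials are orthonormal, and let $c$ be evaluation at $z=1$. Then
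\[
\langle cu,cu'\rangle=\langle u,u'\rangle+\sum_{m\ge1}\bigl(\langle z^mu,u'\rangle+\langle u,z^mu'\rangle\bigr).
\]
Hence $c$ maps the orthogonal complement of $F_{i-1}$ in $z^{-1}F_{i-1}$ isometrically onto $\R^2$. Let $u_i\in F_i$ be a unit vector orthogonal to $F_{i-1}$. Then a chain of lattices is equivalent to an arbitrary sequence of lines $\R cu_i\subset\R^2$, whose angles we call $\theta_i$. The same identity gives
\begin{equation}\label{eq:angle}
\langle xu_{i+1},u_i\rangle=\langle cu_{i+1},cu_i\rangle .
\end{equation}
So the condition at a thick letter says that the lines $i$ and $i+1$ are perpendicular, both before and after the letter. Thus the line is constant along each strand and turns through a right angle at each turnback. The remaining assertions follow.
\end{proof}

The classes of the $d\theta_S$, normalized to be integral generators, identify $H^*(C_v;\Z)$ with the exterior algebra on the circles of $S_v$. For an inclusion $C_{v'}\subset C_v$ as in the lemma, restriction is the merge map of \cite{ORS}. The Gysin map for the coorientation $d\theta_S-d\theta_{S'}$ is the split map, which multiplies by $S-S'$.

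\subsection{Vertices and edges}
By Lemma \ref{lem:tori}, $\Phi\one_{Z_v}$ is a shift of a rank one local system $o_v$ on $C_v$, the orientation sheaf of the negative normal bundle.

\begin{lem}\label{lem:edges}
The real cohomology of $M_v$ is a shift of $H^*(C_v;\Z)$. Each edge map is, up to sign, the restriction or Gysin map of the corresponding inclusion of tori.
\end{lem}
\begin{proof}
Let $a\in v$, and let $s$ be a local equation for $D_a$ in $Z_v$. Write $Q$ for a nondegenerate quadratic form in the remaining normal coordinates. There are two cases.

Suppose $C_{v\setminus a}\subset C_v$. Then $C_v$ is transverse to $D_a$. The Morse lemma with parameters gives $f=Q$, with $s$ a coordinate along $C_v$. So $\Phi$ takes the restriction and Gysin maps of $D_a$ to those of $C_{v\setminus a}\subset C_v$, tensored with $o_v$.

Suppose instead that $C_v\subset C_{v\setminus a}$. Apply the Morse lemma in the directions of $D_a$ normal to $C_{v\setminus a}$, with the other coordinates as parameters. This gives
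\begin{equation}\label{eq:normal}
f=Q+sy
\end{equation}
for some function $y$. Since $f$ is Morse--Bott, $y$ is a coordinate on $C_{v\setminus a}$ cutting out $C_v$. The term $Q$ and the directions along $C_v$ split off, so we may work in the $(s,y)$-plane. Let $j$ be the complement of $\{s=0\}$. As in Lemma \ref{lem:local}, the costalk of $\Phi j_!\one$ at the origin is $R\Gamma_c(\{sy\le0,\ s\ne0\})$, which vanishes. The stalk of $\Phi j_*\one$ is the sum over both signs of $H^*(\{\pm s\ge0\},\{\pm s>0,\ sy<0\})$, which also vanishes. So $\Phi$ takes the restriction map of $D_a$ to an isomorphism on costalks along $C_v$, and the Gysin map of $D_a$ to an isomorphism on stalks. Up to sign, these maps are therefore the Gysin map and the restriction map, respectively, of $C_v\subset C_{v\setminus a}$.

Since tori are orientable, in both cases $o_v$ and $o_{v\setminus a}$ agree on the smaller torus. We now show by induction on $|v|$ that $o_v$ is trivial. This is clear for $v=\emptyset$, and it follows from the inductive hypothesis if $C_v\subset C_{v\setminus a}$ for some $a$. Otherwise each thick letter joins two different circles, and $o_v$ is trivial on the corresponding diagonal subtorus. Two distinct diagonals generate $\pi_1(C_v)$. So we may assume that all thick letters join the same two circles. They then lie in one region, so by the checkerboard coloring their indices have the same parity. This forces $B_v=B_i*B_i$. In that case forgetting the middle flag is a $\PP^1$-bundle $Z_v\to Z_{v\setminus a}$ from which $f$ is pulled back, and $o_v$ is pulled back as well.

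Finally, the bundle $\nu$ of a thick letter is trivial on $C_v$, because its two lines are perpendicular in $\R^2$. The lemma now follows from Lemma \ref{lem:local}.
\end{proof}

\subsection{Signs}
Orient the crossings as in \cite{ORS}. By Lemma \ref{lem:edges}, the differential on the first page of the cube spectral sequence is $\sum_e\kappa(e)F_e$, where $F_e$ is the merge or split map and $\kappa(e)=\pm1$.

Recall from \cite{ORS} that each square face has type $A$, $C$, $X$ or $Y$. The faces of types $X$ and $Y$ are those whose two arcs have interlaced endpoints on one circle; we call them \emph{ladybugs}. On every other face the two composites are nonzero. Let $\phi$ be the $2$-cochain which is $1$ on types $A,X$ and $-1$ on types $C,Y$. It is a cocycle by \cite[Lemma 2.1]{ORS}. Let $\gamma$ be the product of $\phi$ and the coboundary of $\kappa$. Then $\gamma$ is a cocycle, and $\gamma=1$ off the ladybugs because the differential squares to zero. By definition, $\kappa$ is an edge assignment of type $X$ if $\gamma=1$ on all ladybugs, and of type $Y$ if $\gamma=-1$ on all ladybugs. Either type defines the odd Khovanov complex \cite{ORS,Pu}.

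\begin{lem}\label{lem:ladybug}
The cocycle $\gamma$ takes the same value on all ladybugs, for all braid words.
\end{lem}
\begin{proof}
The value of $\gamma$ on a face does not depend on the trivializations of the $o_v$. Nor does it depend on the orientations of the crossings, since reversing one arc of a ladybug changes both its type and the sign of one edge. It is also unchanged if we insert a letter which is thin on the whole face.

Call a ladybug \emph{special} if its letters $a,b$ form a subword $\sigma_i\sigma_i^{-1}$. We first treat these. Work near a point of the smaller critical torus, at which $F^{a-1}=F^a=F^b$. Choose $u_i,u_{i+1}$ so that $(cu_i,cu_{i+1})$ is a positive orthonormal basis there, and extend them to a local frame adapted to $F^{a-1}$. Define coordinates $s_a,s_b$ by
\[
F^a_i=F_{i-1}+\R(u_i+s_au_{i+1}),\qquad F^b_i=F_{i-1}+\R\bigl(u_i+(s_a+s_b)u_{i+1}\bigr).
\]
Then $D_a=\{s_a=0\}$ and $D_b=\{s_b=0\}$. The function $f$ does not involve the middle flag $F^a$, so \eqref{eq:normal} gives
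\[
f=Q+(s_a+s_b)y .
\]
When both letters are thin, $y$ is the normal coordinate to the smaller torus. By \eqref{eq:deriv} and \eqref{eq:angle} it equals $-\langle cu_{i+1},cu_i\rangle$ on the critical torus, so $dy=d\theta_{i+1}-d\theta_i$ at our point. When both letters are thick, a small circle appears between them. To first order, its angle relative to the neighboring circle is $s_a$.

Now orient the two crossings in a fixed way in the local picture of $\sigma_i\sigma_i^{-1}$. The face of sheaves, together with the coorientations defining its two split maps, is then one fixed model in the variables $s_a,s_b,y$, multiplied by a factor common to all four vertices. So the product of the four signs $\kappa(e)$ is a universal constant. The type of the face is also determined by the local picture, since the circle can be closed up on the sphere in only one way. Hence $\gamma$ is constant on special ladybugs.

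Now take any ladybug, with letters $a$ and $b$. Suppose first that $b$ is $\sigma_i$, so that it is thick at the initial vertex. Insert a letter $b'=\sigma_i^{-1}$ just after $b$, and consider the $3$-cube spanned by $a,b,b'$. Our ladybug is the face on which $b'$ is thin. At the initial vertex the arc of $b'$ is interlaced with that of $b$, so $(b,b')$ is a special ladybug. The arcs of $a$ and $b'$ lie on the same side of the circle, opposite to $b$, so they are not interlaced. After surgery along any one of the three arcs, one of the other two joins different circles. So none of the remaining three faces is a ladybug. The cube therefore has exactly two ladybugs, and $\gamma$ agrees on them because it is a cocycle.

If $b$ is $\sigma_i^{-1}$, insert $\sigma_i$ just before it and argue in the same way from the terminal vertex.
\end{proof}

We can now identify the odd specialization.

\begin{thm}\label{thm:odd}
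Let $(C_\odd,d_\odd)$ be the odd Khovanov complex of the closure of $\beta$, with the sign of its quantum grading reversed. Then
\[
\cC_2^\odd(L)\simeq\bigl(C_\odd\otimes\Lambda_\odd,\ d_\odd+\rho d_1+\rho^2d_2+\cdots\bigr),
\]
where $d_m$ is an endomorphism of $C_\odd$ of homological degree $m+1$ and quantum degree $-2m$. There is a spectral sequence from the integral odd Khovanov homology of $L$ to $H^*(X_2(L);\Z)$.
\end{thm}
\begin{proof}
Let $\cC_v=\cC(M_v)\otimes\Lambda_\odd$, and let $t=2^{|S_v|}$. By Lemma \ref{lem:pure}, the reduction of $\cC_v$ modulo $(\eta,\rho)$ has $t$-dimensional cohomology, lying where the weight equals the cohomological degree. By Proposition \ref{prop:real} and Lemma \ref{lem:edges}, its specialization at $\rho=1$ has free cohomology of rank $t$.

The ring $\Lambda_\odd\otimes\Z_{(2)}$ is a graded local domain with maximal ideal $(\eta,\rho)$. Over it a minimal model of $\cC_v$ has $t$ generators, and comparing ranks shows that its differential is zero. Over $\Lambda_\odd[\frac12]=\Z[\frac12][\rho^{\pm1}]$ the cohomology of $\cC_v$ is free as well. It follows that $H^s(\cC_v)$ is the free $\Lambda_\odd$-module on its weight $s$ part, and that this part maps isomorphically to the real cohomology of $M_v$ in degree $s$. So $\cC_v$ is homotopy equivalent to $H^*(C_v;\Z)\otimes\Lambda_\odd$ with zero differential. Its grading agrees with the quantum grading of $\cF(B_v)$, and hence with that of $C_\odd$.

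As in the proof of Theorem \ref{thm:even}, $\cC^\odd_2(L)$ is then the sum of these modules, with a differential whose component of homological degree $m+1$ has coefficients of weight $m\geq0$. These coefficients are integer multiples of $\rho^m$. The component with $m=0$ can be computed at $\rho=1$, where it is $\sum_e\kappa(e)F_e$. By Lemma \ref{lem:ladybug} this is $d_\odd$. Setting $\rho=1$ and filtering by homological degree gives the spectral sequence.
\end{proof}

\begin{rmk}
By Theorem \ref{thm:even}, $\cC_N^\odd(L)/(\eta)$ is a complex of free $\F_2[\rho]$-modules which reduces to the Khovanov--Rozansky complex over $\F_2$. So for every $N$ there is a spectral sequence from $\gl(N)$ homology over $\F_2$ to $H^*(X_N(L);\F_2)$. For $N=2$, the maps $d_m$ have the same bidegrees as the higher differentials of Szab\'o \cite{Sz}. We do not know whether they reduce to his modulo $2$.
\end{rmk}

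\end{document}
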